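\documentclass{elsart}
\usepackage{amsmath,amssymb}

\begin{document}

\begin{frontmatter}

\title{Jump of the stiffness on the Nishimori line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rigorous results are derived for the random-phase $XY$ and Villain models on the square lattice along the whole Nishimori line. The free energy of a boundary twist, with vortices included, is shown to take exactly the spin wave form in the thermodynamic limit, the temperature and the disorder being renormalized to the same value $1/\rho$. The stiffness $\rho$ never lies strictly between $0$ and $8/\pi$. It vanishes above a positive critical temperature and is at least $8/\pi$ at and below it. Spin correlations decay exponentially wherever $\rho$ vanishes. The constant $8/\pi$ is four times that of the pure system and is the value predicted by the renormalization group with vortex freezing.
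\end{abstract}

\begin{keyword}
Random-phase $XY$ model \sep Villain model \sep Nishimori line \sep spin wave theory \sep helicity modulus \sep gauge theory
\end{keyword}

\end{frontmatter}

\section{Introduction}

The stiffness of the pure two-dimensional $XY$ model, in units of the temperature, jumps at the Kosterlitz-Thouless transition. The size $2/\pi$ of the jump was predicted in \cite{NK}, a discontinuity was proved in \cite{Chayes}, and proofs of the universal critical behaviour have recently been given \cite{OpenAI}. Much less is established when the bonds carry random phases, since frustration removes the usual correlation inequalities.

The first renormalization-group study of the random system \cite{RSN} found vortices to be relevant whenever the temperature $T$ is at most the variance $\sigma$ of the phases. Later studies \cite{NSKL,Tang,Scheidl,CLD} took into account the freezing of vortices for $T<2\sigma$. They predict that order survives in this region until the renormalized variance reaches $\pi/8$.

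On the Nishimori line $T=\sigma$, gauge invariance gives exact identities \cite{ON,N02} and a proof of long-range order in three and more dimensions \cite{AMMSS,GS}. Nishimori \cite{N02} found that the spin wave theory reproduces these identities for the Villain model, and asked whether the renormalization group overlooks something on this line. The quantities evaluated there are analytic in $T$ and do not detect the transition. A modified jump has been predicted for a related integer loop model on its Nishimori line \cite{TWFPA}, but we know of no proof of a jump for that model or for those considered here.

In this paper we extend the exactness of the spin wave theory to the response to a twist, which does detect the transition. We then prove that the stiffness jumps, and by at least $8/\pi$. Section 2 lists the results and Sections 3 to 7 contain the proofs.

\section{Random-phase $XY$ and Villain models}

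Each bond $b=(x,y)$ of the square lattice is oriented to the right or upward, and $(d\theta)_b=\theta_y-\theta_x$. Let $p$ be one of the normalized densities on the circle
\begin{equation}
 p(\alpha)\propto e^{K\cos\alpha}\quad(XY),\qquad
 p(\alpha)\propto\sum_{m\in\mathbb Z}e^{-K(\alpha-2\pi m)^2/2}\quad(\mbox{Villain}).
\end{equation}
The quenched phases $A_b$ are independent with density $p$, and the Boltzmann factor of a bond is $p(A_b-d\theta_b)$. This is the Nishimori condition $T=\sigma=1/K$. We write $[\,\cdot\,]$ for the average over $A$.

A {\em cell} $Q$ of side $L$ is a lattice translate of $[0,L]^2$. It owns the $2L^2$ bonds of the square that are not on the top or right side, so the cells of a tiling have disjoint sets of bonds. Its partition function, with $\theta=0$ on the boundary, is
\begin{equation}
 Z_Q(A)=\int\prod_{b\in Q}p(A_b-d\theta_b)\prod_{x\ {\rm interior}}\frac{d\theta_x}{2\pi}.
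\end{equation}
For $Q=[0,L]^2$ we write $Z_L$. A vector $v\in\mathbb R^2$ is identified with the field equal to $v_1$ on horizontal and $v_2$ on vertical bonds. Then $Z_L(A-v)$ is the partition function with the twisted boundary condition $\theta_x=v\cdot x$. The stiffness, or helicity modulus divided by the temperature, is
\begin{equation}
 \rho_L=-\frac1{L^2}\frac{\partial^2}{\partial v_1^2}[\log Z_L(A-v)]\Big|_{v=0}.
\end{equation}
The following four statements hold for both models.

{\bf (I)} For every $K$ the limit $\rho=\lim_L\rho_L$ exists and equals $\inf_L\rho_L$. There are random vectors $\tau_L$, converging in law to a centred Gaussian with covariance $\rho$ times the identity, such that for every $v$
\begin{equation}
 -\log\frac{Z_L(A-v/L)}{Z_L(A)}=\frac{\rho}{2}|v|^2-v\cdot\tau_L+o(1)
 \label{sw}
\end{equation}
in probability as $L\to\infty$.

The spin wave theory has the Boltzmann factor $e^{-(A_b-d\theta_b)^2/2T}$ and Gaussian phases. It gives (\ref{sw}) with $1/T$ in place of $\rho$ and with variance $\sigma/T^2$ for $\tau_L$. Thus (\ref{sw}) is the spin wave formula with renormalized parameters $T_R=\sigma_R=1/\rho$. Our main result restricts their value.

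{\bf (II)} The stiffness is non-decreasing in $K$, and there is $0<K_c<\infty$ such that
\begin{equation}
 \rho=0\quad(K<K_c),\qquad \rho\ge\frac8\pi\quad(K\ge K_c).
 \label{jump}
\end{equation}

Let $G(x,y)=[\langle e^{i(\theta_x-\theta_y)}\rangle]$ be the correlation function on a finite subgraph with free boundary. The bounds below are uniform in the subgraph.

{\bf (III)} For every $K<K_c$ there are $C,c>0$ such that
\begin{equation}
 |G(x,y)|\le Ce^{-c|x-y|}.
\end{equation}
The same bound holds at every other temperature if the distribution of the phases is kept fixed.

Let $s_b=-p'(A_b)/p(A_b)$ be the bond current, equal to $K\sin A_b$ for the $XY$ model. For a finite set $S$ of sites, $\langle f\rangle_S$ denotes the thermal average of $f(A-d\theta)$ with $\theta=0$ outside $S$. Put $q_n=[\langle s_b\rangle_S^2]$, where $S$ consists of the sites within distance $n$ of $b$.

{\bf (IV)} For every $K\ge K_c$ and $\epsilon>0$ there are $C,c>0$ such that
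\begin{equation}
 G(x,y)\le C|x-y|^{-1/(\pi\rho)+\epsilon},\qquad q_n-q_\infty\ge\frac{c}{n^2}.
 \label{power}
\end{equation}
The second inequality shows that the influence of the boundary on the bulk does not decay exponentially for any $K\ge K_c$.

By (I)--(III), the inequality $\rho_L<8/\pi$ for a {\em single} size $L$ implies exponential decay, and every $K<K_c$ is reached by this criterion. Even $L=1$ is useful. We have $\rho_1=\int p'^2/p$, which equals $KI_1(K)/I_0(K)<K$ for the $XY$ model. Also $\rho_1<K$ for the Villain model, where $s_b$ is the conditional mean of $K$ times a Gaussian phase given its value modulo $2\pi$. The Bessel series give $\rho_1<2.54<8/\pi$ at $K=3.1$. Hence
\begin{equation}
 1/K_c<0.323\quad(XY),\qquad 1/K_c<\pi/8\quad(\mbox{Villain}).
\end{equation}
The Monte Carlo estimate of the multicritical point of this $XY$ model is about $0.31$ \cite{APV}. Since $\rho<K$, (\ref{power}) also shows that the unrenormalized spin wave exponent $T/\pi$ is not exact at any temperature.

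\section{Gauge transformation}

Call a function of $A$ $S$-invariant if it is unchanged by $A\to A+d\theta$ for all $\theta$ supported in $S$. Let $g$ be such a function. If we substitute $A\to A-d\theta$ in $[fg]$ and average over $\theta$, we get the integral of $g\langle f\rangle_S$ against the partition function. The same happens with $\langle f\rangle_S$ in place of $f$. Therefore
\begin{equation}
 [fg]=[\langle f\rangle_S\,g].
\end{equation}
So $\langle\cdot\rangle_S$ is the conditional expectation, or orthogonal projection, onto the $S$-invariant functions. This is the known Bayesian meaning of the Nishimori line \cite{Iba}. The projections decrease as $S$ grows, and in particular $q_n$ has a limit. We write $\langle\cdot\rangle_Q$ when $S$ is the interior of $Q$.

For a real bond field $a$ put
\begin{equation}
 R_Q(a)=\frac{Z_Q(A-a)}{Z_Q(A)}=\Big\langle\prod_{b\in Q}\frac{p(A_b-a_b)}{p(A_b)}\Big\rangle_Q,\qquad
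 j_Q(a)=\sum_{b\in Q}a_b\langle s_b\rangle_Q .
\end{equation}
Then $[R_Q(a)]=1$, and $j_Q(a)$ is the term of $R_Q(a)$ linear in $a$. Suppose that a finite region is tiled by cells, and that $g$ is a function of its bonds which is invariant in the interior of each cell. The cells decouple, so
\begin{equation}
 [g(A+a)]=\Big[g\prod_QR_Q(a)\Big].
 \label{shift}
\end{equation}
If the region is itself a cell $\Lambda$, then $R_\Lambda=\langle\prod_QR_Q\rangle_\Lambda$ and $j_\Lambda=\langle\sum_Qj_Q\rangle_\Lambda$.

Let $Q$ have side $\ell$, let $e_1,e_2$ be the unit vectors, and put $(a,a')_Q=\sum_{b\in Q}a_ba'_b$. Expanding $\log R_Q$ and using $[R_Q]=1$ gives $\ell^2\rho_\ell=[j_Q(e_1)^2]$. The bonds on the sides of $Q$ contribute independent centred terms to $j_Q$, and the rest has the symmetries of the square because $p$ is even. Hence $[j_Q(v)j_Q(v')]=\rho_\ell(v,v')_Q$ for constant vectors.

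We say that $a$ has {\em scale} $D\ge1$ on $Q$ if it is $O(D^{-1})$ there and differs from a constant vector by $O(D^{-2})$. Since $p$ is smooth and positive, $\log R_Q(a)=O(D^{-1})$ uniformly in $A$. If $a'$ has scale $D'$, Taylor expansion gives
\begin{align}
 [R_Q(a)R_Q(a')]&=1+\rho_\ell(a,a')_Q+O(D^{-2}D'^{-1}+D^{-1}D'^{-2}),\label{RR}\\
 [R_Q(a)\log R_Q(a)]&=\tfrac12\rho_\ell(a,a)_Q+O(D^{-3}),\label{RlogR}\\
 [R_Q(a)j_Q(e_1)]&=\rho_\ell(a,e_1)_Q+O(D^{-2}).\label{Rj}
\end{align}
Here and in Sections 4 to 6, constants may depend on $K$ and on the side of the small cells, but not on the size of the system.

We next show that $\rho_L$ is non-decreasing in $K$. For $K'<K$, the phases at $K'$ can be written as $A+\xi$, with $A$ distributed as at $K$ and $\xi$ independent. This is clear for the Villain model. For the $XY$ model, the function $u=e^{r\cos\alpha}$ solves $\Delta u=u$. Its values on the circle of radius $K'$ are therefore the convolution of its values at radius $K$ with a positive Poisson kernel (cf.\ \cite{PY}).

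Let $g$ be the function $j_Q(e_1)$ belonging to $K'$. For fixed $\xi$, $g(A+\xi)$ is invariant, so (\ref{shift}) and the Schwarz inequality give, after averaging over $\xi$ as well,
\[
 L^2\rho_L(K')=\frac{d}{dt}[g(A+\xi+te_1)]\Big|_{t=0}=[g(A+\xi)j_Q(e_1)]
 \le L^2\sqrt{\rho_L(K')\rho_L(K)} .
\]

\section{Spin wave theory}

Tile $\Lambda=[0,L]^2$ by $\lfloor L/\ell\rfloor^2$ cells of side $\ell$ and $O(\ell L)$ cells of side 1, and define
\[
 \tau_L=\frac1L\big(j_\Lambda(e_1),j_\Lambda(e_2)\big),\qquad
 W_{L,\ell}=\frac1L\sum_Q\big(j_Q(e_1),j_Q(e_2)\big).
\]
The terms of $W_{L,\ell}$ are independent, and $\tau_L$ is an orthogonal projection of $W_{L,\ell}$. Thus $\rho_L\le\rho_\ell+O(\ell/L)$, which proves $\lim\rho_L=\inf\rho_L$. By the Pythagorean theorem,
\begin{equation}
 \lim_{L\to\infty}\big[|W_{L,\ell}-\tau_L|^2\big]=2(\rho_\ell-\rho).
 \label{close}
\end{equation}
By the central limit theorem $W_{L,\ell}$ is asymptotically Gaussian with variance $\rho_\ell$ per component. Letting $\ell\to\infty$ gives the limit law of $\tau_L$.

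Let $\Pi=\prod_QR_Q(v/L)$. The remainders $\log R_Q(v/L)-j_Q(v)/L$ are independent and $O(L^{-2})$. On a cell of side $\ell$ their mean is $-\rho_\ell\ell^2|v|^2/2L^2+O(L^{-3})$. Hence $\log\Pi=v\cdot W_{L,\ell}-\rho_\ell|v|^2/2+o(1)$ in probability.

The second moments of $\Pi$ and $e^{v\cdot\tau_L}$ are bounded uniformly in $L$ and $\ell$. Indeed, Jensen's inequality bounds each by a product of $2L^2$ one-bond factors $1+O(L^{-2})$. With (\ref{close}) we obtain
\[
 \lim_{\ell\to\infty}\limsup_{L\to\infty}\Big[\big|\Pi-e^{v\cdot\tau_L-\rho|v|^2/2}\big|\Big]=0 .
\]
The conditional expectation $\langle\cdot\rangle_\Lambda$ turns $\Pi$ into $R_\Lambda(v/L)$ and leaves the exponential unchanged. Since $\tau_L$ is tight we may take logarithms, and (I) follows.

We now prove (\ref{power}) assuming $\rho>0$. For the first inequality we use the complex rotation of McBryan and Spencer \cite{MS}, applied to the disorder. The function $\Psi=\langle e^{i(\theta_x-\theta_y)}\rangle$ obeys
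\begin{equation}
 \Psi(A+d\theta)=e^{i(\theta_x-\theta_y)}\Psi(A),
 \label{cov}
\end{equation}
and $[|\Psi|^2]=[\Psi]=G(x,y)$ on the Nishimori line \cite{ON,N02}. Cover the subgraph by cells of side $\ell$, and split those containing $x$ or $y$ into unit cells. Put $r=|x-y|$ and
\[
 f_u=\frac1{4\pi\rho_\ell}\log\frac{1+|u-y|^2}{1+|u-x|^2}.
\]
Both $f_x-f_y$ and $\rho_\ell\sum_b(df_b)^2$, summed over the plane, equal $(\pi\rho_\ell)^{-1}\log r+O(1)$. The field $df$ has scale $1+{\rm dist}(Q,\{x,y\})$. By (\ref{shift}),
\[
 e^{it(f_x-f_y)}[\Psi]=\Big[\Psi\prod_QR_Q(t\,df)\Big].
\]
Since $p$ is entire, this identity and (\ref{RR}) extend to complex $t$. At $t=-i$ the Schwarz inequality gives $G^2r^{2/(\pi\rho_\ell)}\le CGr^{1/(\pi\rho_\ell)}$. It remains to take $\ell$ large.

For the second inequality let $U=[0,L]^2$ and $\Lambda'=[-L,2L]^2$, and let $a$ equal $e_1$ on $U$ and zero elsewhere. The field $e_11_{[0,1]^2}$ is not divergence-free. So there is a smooth $f$, compactly supported in $(-1,2)^2$, with $\gamma=\int|e_11_{[0,1]^2}-\nabla f|^2<1$. Fix $\ell$ with $\gamma\rho_\ell<\rho$, and let $L$ be a large multiple of $\ell$.

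By gauge invariance, $j_{\Lambda'}(a)$ is unchanged if we subtract $d(Lf(\cdot/L))$ from $a$. Comparison with the tiling by cells of side $\ell$ then gives $[j_{\Lambda'}(a)^2]\le\gamma\rho_\ell L^2+O(L)$. On the other hand $[j_U(a)^2]\ge\rho L^2$. Hence
\[
 \Big\|\sum_ba_b\big(\langle s_b\rangle_U-\langle s_b\rangle_{\Lambda'}\big)\Big\|_2\ge cL .
\]
The difference of the two nested projections is a projection, and the $s_b$ are independent. The bonds within $\delta L$ of the boundary of $U$ therefore contribute at most $C\sqrt\delta L$ to this norm. For a small fixed $\delta$, one of the other $O(L^2)$ bonds must have
\[
 [\langle s_b\rangle_U^2]-[\langle s_b\rangle_{\Lambda'}^2]=\|\langle s_b\rangle_U-\langle s_b\rangle_{\Lambda'}\|_2^2\ge c'L^{-2}.
\]
The left side is at most $q_n-q_\infty$ for $n<\delta L$. This proves (\ref{power}).

\section{Half vortices}

We show here that $0<\rho<8/\pi$ is impossible. Half a vortex pair and its negative differ by a gauge transformation, so $\tau_L$ responds to both in the same way. They displace $W_{L,\ell}$ in opposite directions. If $\rho<8/\pi$ and the positions are random, the insertion leaves the disorder typical enough for this to contradict (\ref{close}).

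Assume $0<\rho<8/\pi$, and fix $\ell$ and $\beta$ with
\begin{equation}
 \pi\rho_\ell/4<\beta<2 .
 \label{beta}
\end{equation}
Let $m$ be a multiple of $\ell$ and $L$ a large multiple of $2m$. Let $\zeta=(x,y)$ be a pair of plaquette centres, with $x$ within $L/16$ of $(L/2,3L/4)$ and $y$ within $L/16$ of $(L/2,L/4)$. Fix a smooth $\chi$, compactly supported in $(0,1)^2$ and equal to 1 on $[1/8,7/8]^2$. In complex notation, and with the principal branch, put
\[
 \varphi(u)=\chi(u/L)\arg\frac{u-x}{u-y}.
\]
This function jumps by $2\pi$ across the segment from $x$ to $y$, and its gradient extends smoothly to all $u\ne x,y$. Let $h_\zeta(b)$ be {\em one half} of the integral of this gradient along $b$. Then $2h_\zeta\equiv d\varphi$ modulo $2\pi$, and $\varphi$ vanishes on the boundary of $\Lambda$. Therefore
\begin{equation}
 \tau_L(A+h_\zeta)=\tau_L(A-h_\zeta).
 \label{same}
\end{equation}
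The sum of $2h_\zeta$ along a row is $2\pi$ if the row passes between $x$ and $y$, and zero otherwise. Hence
\begin{equation}
 (h_\zeta,e_1)_\Lambda=\pi(x_2-y_2)\ge3\pi L/8>L.
 \label{dipole}
\end{equation}
The field $h_\zeta$ has scale $D_Q=1+{\rm dist}(Q,\{x,y\})$.

Let $P$ be the law of $A$, and $P_\pm$ the law of $A\pm h_\zeta$ with $\zeta$ uniformly distributed. We claim that, for all large $M$ and all events $E$ invariant in the interiors of the cells of side $\ell$,
\begin{equation}
 P_\pm(E)\le Ce^{-cM}+Ce^M\sqrt{P(E)} .
 \label{contig}
\end{equation}
The proof adapts the truncated second moment method for Gaussian multiplicative chaos \cite{Berestycki}. It is the same for both signs, so we treat $P_+$.

For $r\in\{0,1,2,4,8,\dots\}$ with $r\le L$, put $t_r=\log(2L/(1+r))$. Consider the cells of side $\ell$ in the upper half of $\Lambda$ at distance at least $r$ from $x$. In this half $\nabla\varphi=\nabla\arg(u-x)+O(1/L)$. Sums over these cells therefore satisfy
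\[
 \sum(h_\zeta,h_\zeta)_Q\le\frac\pi2t_r+O(1),\qquad \sum D_Q^{-2}=O(1+t_r),\qquad\sum D_Q^{-3}=O(1).
\]
Under the law of $A+h_\zeta$ with $\zeta$ fixed, the variables $\log R_Q(h_\zeta)$ are independent and $O(1/D_Q)$. By (\ref{RlogR}), their sum has mean at most $\pi\rho_\ell t_r/4+O(1)$. Hoeffding's inequality and (\ref{beta}) show that
\begin{equation}
 \sum\log R_Q(h_\zeta)\le\beta t_r+M
 \label{barrier}
\end{equation}
fails with probability at most $e^{-c(t_r+M)}$. Let $B_\zeta$ be the event that (\ref{barrier}), and its analogue for $y$ in the lower half, hold for all $r$. With $\Pi_\zeta=\prod_QR_Q(h_\zeta)$, summation over $r$ gives
\begin{equation}
 [\Pi_\zeta(1-1_{B_\zeta})]\le Ce^{-cM}.
 \label{first}
\end{equation}

Take a second pair $\zeta'=(x',y')$. Let $r$ and $r'$ be the largest allowed values not exceeding $|x-x'|/2$ and $|y-y'|/2$. Call a cell inner if it lies in the upper half at distance less than $r$ from $x$, or in the lower half at distance less than $r'$ from $y$.

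On the inner cells around $x$, the scale of $h_{\zeta'}$ is at least $c(1+r)$, and $\sum1/D_Q\le C(1+r)$. The same holds around $y$. By (\ref{RR}), the product of $[R_Q(h_\zeta)R_Q(h_{\zeta'})]$ over the inner cells is bounded by a constant. On the other cells we bound the product of $R_Q(h_\zeta)$ by (\ref{barrier}), after which each $R_Q(h_{\zeta'})$ averages to one. The result is
\[
 [\Pi_\zeta1_{B_\zeta}\Pi_{\zeta'}]\le Ce^{2M}\Big(\frac{L}{1+|x-x'|}\Big)^\beta\Big(\frac{L}{1+|y-y'|}\Big)^\beta .
\]
Since $\beta<2$, the mean over $\zeta$ and $\zeta'$ is at most $Ce^{2M}$. By (\ref{shift}), $P_+(E)$ is the mean over $\zeta$ of $[\Pi_\zeta1_E]$. So (\ref{first}) and the Schwarz inequality give (\ref{contig}).

Now let $\tau$ and $W$ be the first components of $\tau_L$ and $W_{L,m}$. Under the law of $A\pm h_\zeta$, $W$ is a sum of independent terms of size $O(1/L)$. Its variance is $\rho_m+O(L^{-2}\sum D_Q^{-1})=\rho_m+o(1)$. By (\ref{Rj}), its mean is $\pm\rho_m(h_\zeta,e_1)_\Lambda/L+O(L^{-1}\log L)$. These estimates are uniform in $\zeta$. The central limit theorem, (\ref{dipole}) and $\rho_m\ge\rho$ give
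\[
 \liminf_LP_\pm(\pm W>\rho/2)\ge\Phi(\sqrt\rho/2)>\tfrac12 ,
\]
where $\Phi$ is the standard normal distribution function.

The event $E=\{|W-\tau|>\rho/2\}$ has the invariance required in (\ref{contig}), and the constants there do not depend on $m$. By (\ref{close}), $\limsup_LP(E)\to0$ as $m\to\infty$, so the same is true of $P_\pm(E)$. For large $m$ and $L$ we thus have $P_+(\tau>0)>1/2$ and $P_-(\tau<0)>1/2$. But $\tau$ has the same law under $P_+$ and $P_-$ by (\ref{same}). This contradiction proves that
\begin{equation}
 \rho=0\quad\mbox{or}\quad\rho\ge8/\pi .
 \label{gap}
\end{equation}

\section{Decay of correlations}

Suppose that $\rho=0$. From now on distances are measured in the maximum norm. Let $|x-y|>2r$. Let $\Psi$ be a function of finitely many phases with $|\Psi|\le1$. Assume that (\ref{cov}) holds for every $\theta$ that is constant on each of the two balls of radius $r$ around $x$ and $y$. We shall prove
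\begin{equation}
 |[\Psi]|\le C(1+r)^2e^{-c(|x-y|-2r)},
 \label{decay}
\end{equation}
with constants depending only on $p$. The thermal two-point function at any temperature satisfies the assumption with $r=0$, so (\ref{decay}) and (II) imply (III).

We first show that a large cell is insensitive to its boundary condition, even one with winding. Let $\kappa\in\{0,1\}^4$ have even sum. Impose boundary angles that increase linearly by $\pi\kappa_i$ along the $i$th side of $\Lambda$, in the direction of its bonds. They are consistent modulo $2\pi$ and have a winding number $w\in\{0,\pm1\}$. The partition function $Z^\kappa(A)$ is a probability density in $A$, and it is unchanged by a common rotation of the boundary angles.

Let $z$ be a plaquette centre within $L/4$ of the centre of $\Lambda$. The boundary angle minus $w\arg(u-z)$ has no winding. It therefore lifts to a continuous real function $g_z(u/L)$ which is smooth on each side. Extend $g_z$ to the unit square by adding the two linear interpolations between opposite sides and subtracting the bilinear interpolation of the corner values. Its first and second derivatives are bounded uniformly in $z$ and $L$.

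Let $a_z(b)$ be the integral along $b$ of the gradient of $w\arg(u-z)+g_z(u/L)$. Then $Z^\kappa(A)=Z_L(A-a_z)$ for every $z$. The field $a_z$ has scale $1+{\rm dist}(Q,z)$, and
\[
 (a_z,a_{z'})_\Lambda\le C_0\log\frac{3L}{1+|z-z'|}
\]
with an absolute constant $C_0$. For $L$ a multiple of $\ell$, the ratio $Z^\kappa/Z_L$ is the projection of the mean over $z$ of $\prod_QR_Q(a_z)$. The errors in (\ref{RR}) add up to $O((1+|z-z'|)^{-1/2})$. Hence
\[
 \Big[\Big(\frac{Z^\kappa}{Z_L}\Big)^2\Big]\le\mathop{\rm mean}_{z,z'}
 \Big(\frac{3L}{1+|z-z'|}\Big)^{C_0\rho_\ell}\exp\frac{C_\ell}{\sqrt{1+|z-z'|}} .
\]
As $L\to\infty$ and then $\ell\to\infty$, the right side tends to 1 because $\rho_\ell\to0$. So $\int|Z^\kappa-Z_L|\,dA=[|Z^\kappa/Z_L-1|]$ can be made arbitrarily small. Fix $L$ with $\int\min_\kappa Z^\kappa\,dA\ge9/10$. There are then probability densities $Z^*$ and $\tilde Z^\kappa$ with
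\begin{equation}
 Z^\kappa=\tfrac9{10}Z^*+\tfrac1{10}\tilde Z^\kappa\qquad\mbox{for all }\kappa .
 \label{erase}
\end{equation}

The rest is a comparison with percolation, of the kind used in \cite{PW,ABA}. Tile a large square, containing the two balls and the bonds of $\Psi$, by cells of side $L$. Give each corner $v$ an independent fair bit $\eta_v$, and define a random gauge transformation $\theta$ as follows. At a corner, $\theta_v=\pi\eta_v$. Along a side, $\theta$ increases linearly by $\pi$ if the two bits differ and is constant otherwise. At interior sites the angles are independent and uniform.

Put $Y=A+d\theta$. Given $\eta$, the restrictions of $Y$ to the cells are independent with densities $Z^{\kappa(Q)}$, where $\kappa(Q)$ records which adjacent bits differ. By (\ref{erase}) we can mark cells independently with probability $1/10$, independently of $\eta$, in such a way that $Y$ has density $Z^*$ on each unmarked cell. Cells that meet one of the balls are always marked.

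Condition on $Y$, on the marks, on $\kappa(Q)$ for the marked cells, and on the differences of $\theta$ within each cell that meets a ball. The bits are then uniform subject to the recorded values of $\kappa$. Join marked cells that share a corner. If the two balls lie in different clusters, flipping all bits in the cluster of $x$ preserves the conditional law and reverses the sign of $e^{-i(\theta_x-\theta_y)}$. The conditional mean of this factor is then zero.

Let $\theta'$ equal $\theta-\theta_x$ on the first ball, $\theta-\theta_y$ on the second, and zero elsewhere. It is fixed by the conditioning. Applying (\ref{cov}) to $\theta-\theta'$ gives
\[
 \Psi(A)=e^{-i(\theta_x-\theta_y)}\Psi(Y-d\theta').
\]
So $|[\Psi]|$ is at most the probability that the balls lie in one cluster. This requires a self-avoiding chain of $N\ge(|x-y|-2r)/L-C$ randomly marked cells starting near the first ball. Its probability is at most $C(1+r)^2(8/10)^N$, which proves (\ref{decay}).

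\section{Low temperatures}

It remains to show that $\rho>0$ for large $K$, and we do so by violating (\ref{decay}). We lift the phases to real numbers whose circulations are, with high probability, gauge invariant. The lift is corrected scale by scale, in the spirit of the multiscale decoders of \cite{BH,AMMSS}.

For bond fields write $X(J)=\sum_bX_bJ_b$ and $\|J\|^2=\sum_bJ_b^2$, and similarly for plaquette fields. Let ${\rm curl}\,X$ be the circulation around a plaquette, and define $\nabla^\perp\psi$ by $({\rm curl}\,X)(\psi)=X(\nabla^\perp\psi)$. Bonds and plaquettes are located at their centres. In this section $C$ and $c$ are absolute constants. We choose first $\epsilon$ small, then $L_0$ large, then $K$ large, and put $L_{k+1}=L_k^{3/2}$.

We construct real fields $X^k$ on bonds and $F^k$ on plaquettes with the following properties.
\begin{itemize}
\item[(a)] $X^k\equiv A$ and $F^k\equiv{\rm curl}\,A$ modulo $2\pi$, and $F^k$ is gauge invariant.
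\item[(b)] Each value of $X^k$ and $F^k$ is bounded by $L_k^{12}$, depends only on the phases within distance $L_k$, and is almost surely odd under $A\to-A$.
\item[(c)] The integer field $n^k=({\rm curl}\,X^k-F^k)/2\pi$ has $P(n^k_z\ne0)\le L_k^{-100}$.
\item[(d)] $P(X^k_b\ne X^{k-1}_b)\le L_{k-1}^{-96}$ for $k\ge1$.
\end{itemize}
For $k\le7$, let $X^k$ and $F^k$ be the representatives of $A$ and ${\rm curl}\,A$ in $(-\pi,\pi]$. The variance of $X^0_b$ tends to zero as $K\to\infty$, so (a)--(d) hold.

By (b) and (d), the field $X^k-X^{k-1}$ is centred, has range of dependence $2L_k$, and has variance at most $4L_k^{-40}$ on each bond. At every level already constructed we therefore have
\begin{equation}
 \|X^k(J)\|_2\le\Big(\|X^0_b\|_2+C\sum_{i\ge1}L_i^{-19}\Big)\|J\|\le\epsilon\|J\| .
 \label{var}
\end{equation}

{\em The construction.} Let $k\ge7$. Put $\ell=L_k$, $L=L_{k+1}$ and $\lambda=L_{k-7}$, so that $\lambda^{17}\le\ell\le\lambda^{18}$. Let $r_0=\ell^{1.1},r_1,\dots,r_{401}=\ell^{1.4}$ be a geometric progression, and write $r_*=r_{401}$. For a plaquette $z$ and $1\le i\le401$, let $\psi_{z,i}$ be 1 within distance $r_{i-1}$ of $z$, zero beyond $r_i$, and linear in the logarithm of the distance in between. The field $J_{z,i}=\nabla^\perp\psi_{z,i}$ is supported in the annulus with radii $r_{i-1}-1$ and $r_i+1$. It is bounded by $1/\ell$, and $\|J_{z,i}\|^2\le C/\log\ell$.

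Let $\mu_z$ be the median of the 401 gauge-invariant numbers
\begin{equation}
 -F^k(\psi_{z,i})/2\pi=n^k(\psi_{z,i})-X^k(J_{z,i})/2\pi .
 \label{test}
\end{equation}
Rank the plaquettes by $|\mu_z|$, breaking ties lexicographically. If $z$ ranks highest within distance $3r_*$, let $\hat n_z$ be the integer nearest to $\mu_z$, with ties rounded toward zero. Otherwise let $\hat n_z=0$. Put $F^{k+1}=F^k+2\pi\hat n$.

Divide the support of $n^k-\hat n$ into clusters by joining points at distance at most $2r_*$. Call a cluster removable if it has diameter at most $2r_*$ and total charge zero. In each removable cluster, carry every charge to the lexicographically first point along a dual path, first horizontally and then vertically. This defines an integer bond field whose curl is the restriction of $n^k-\hat n$ to the cluster. Subtract $2\pi$ times the sum of these fields from $X^k$ to get $X^{k+1}$. Then $n^{k+1}$ is $n^k-\hat n$ with the removable clusters deleted.

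{\em Properties (a), (b) and (d).} Property (a) and oddness follow from the definitions. The new values depend on phases within $9r_*\le L$ and are bounded by $Cr_*^4\ell^{12}\le L^{12}$. A removable cluster has at least two points, and at most one of them is in the support of $\hat n$. It therefore meets the support of $n^k$. A given bond is thus changed with probability at most $Cr_*^2\ell^{-100}\le\ell^{-96}$.

{\em Property (c).} Fix a plaquette $z_0$, and let $\Delta$ be the ball of radius $L$ around it. Call a plaquette bad if $n^k\ne0$ there, and a bond bad if $X^k\ne X^{k-7}$ there. Each is bad with probability at most $7\lambda^{-96}\le\ell^{-5}$. These events are independent at mutual distances above $3\ell$. We impose three conditions.
\begin{itemize}
\item[(i)] The support of $n^k$ in $\Delta$ has diameter at most $3\ell$. This fails with probability at most $CL^4\ell^{-200}=C\ell^{-194}$.
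\item[(ii)] The bad points in $\Delta$ are covered by 100 balls of radius $3\ell$. This fails with probability at most $(CL^2\ell^{-5})^{101}=C'\ell^{-202}$.
\item[(iii)] $|X^{k-7}(J_{z,i})|\le1$ for all $z\in\Delta$ and all $i$.
\end{itemize}
To estimate (iii), cut the plane into blocks of side $3\lambda$ and sort them into four classes by the parities of their coordinates. Within a class, the contributions of the blocks to $X^{k-7}(J_{z,i})$ are independent and centred. Each is bounded by $C\lambda^{14}/\ell\le\lambda^{-2}$. By (\ref{var}), their variances add up to at most $C\epsilon^2/\log\ell$. Bernstein's inequality gives
\[
 P\big(|X^{k-7}(J_{z,i})|>1\big)\le8\exp\Big(-\frac{c}{\epsilon^2/\log\ell+\lambda^{-2}}\Big)\le\ell^{-200}.
\]
So (i)--(iii) hold except with probability at most $\ell^{-150}=L^{-100}$. We show that they imply $n^{k+1}_{z_0}=0$.

Let $\nu$ be the total charge of $n^k$ in $\Delta$. By symmetry we may assume $\nu\ge0$. Let $z_1$ be a point of the support of $n^k$ in $\Delta$, or $z_0$ if there is none. Take any $z$ within $L/2$ of $z_0$. Each ball in (ii) meets at most two of the annuli around $z$, so at least 201 annuli contain no bad point. For each of these, (i) puts the whole support on one side of the annulus. By (iii), the number (\ref{test}) is then within $1/2\pi$ of $\nu$ if $z_1$ is inside, and within $1/2\pi$ of zero if $z_1$ is outside. The median lies between the extremes of these numbers. Consequently
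\[
 -\tfrac14<\mu_z<\nu+\tfrac14,\qquad |\mu_z|<\tfrac14\ \mbox{ if }|z-z_1|>r_*,\qquad
 \mu_z>\nu-\tfrac14\ \mbox{ if }z=z_1 .
\]
If $|z_1-z_0|>2r_*$, both $n^k$ and $\hat n$ vanish at $z_0$, and we are done. Otherwise consider the ball of radius $L/2$ around $z_0$. If $\nu=0$, then $\hat n$ vanishes there. If $\nu>0$, every plaquette of this ball with $|\mu_z|\ge1/4$ is within $r_*$ of $z_1$. The highest of them receives $\hat n=\nu$ and the others receive zero. In both cases $n^k-\hat n$ is neutral in the ball, and its support has diameter at most $r_*+3\ell$ and lies near $z_1$. The support is therefore empty or a removable cluster. This proves (c).

{\em Positivity of the stiffness.} Let $r=4\lceil L_k\rceil$, $x=(0,0)$ and $y=(10r,0)$. Let $\Gamma$ be the unit flow along the straight path from $x$ to $y$. For each integer $|t|\le r$, take a simple lattice path from $x$ to $y$ within distance 2 of the broken line through $(5r,t)$. Let $I$ be the mean of the unit flows along these paths. Write $I=I'+I''$, where $I'$ is the part within $r/2$ of $x$ or $y$. The flow $I''$ is $O(1/r)$ on $O(r^2)$ bonds, so $\|I''\|\le C$.

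Since $I-\Gamma$ has no divergence, it equals $\nabla^\perp\psi$ for some $\psi$ supported on $O(r^2)$ plaquettes. Define
\[
 \Psi=\exp\big\{-i\big(A(\Gamma)+F^k(\psi)-X^k(I')\big)\big\}.
\]
Here $F^k(\psi)$ is gauge invariant, and $X^k(I')$ depends only on bonds inside the two balls of radius $r$. So $\Psi$ satisfies the assumption of Section 6. If $n^k$ vanishes on the support of $\psi$, then $F^k(\psi)=X^k(I-\Gamma)$ and $\Psi=e^{-iX^k(I'')}$. By (c) and (\ref{var}),
\[
 {\rm Re}\,[\Psi]\ge1-C\epsilon^2-CL_k^{-98}\ge\tfrac12\qquad\mbox{for all }k .
\]
This is incompatible with (\ref{decay}), so $\rho>0$ for large $K$.

By (I) and (\ref{gap}), the set of $K$ with $\rho>0$ is the intersection over $L$ of the sets $\{K:\rho_L\ge8/\pi\}$. Each $\rho_L$ is continuous and non-decreasing in $K$, and $\rho_1<K$. The set is therefore a half-line $[K_c,\infty)$ with $0<K_c<\infty$. This completes the proof of (II), and with it the proofs of (III) and (IV).

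\section{Conclusion}

The spin wave theory describes the response to a twist exactly at every point of the Nishimori line. For this quantity, vortices and anharmonicity only replace $T$ and $\sigma$ by a common value $\sigma_R=1/\rho$. This value is either at most $\pi/8$ or infinite, and in the latter case spin correlations decay exponentially. The proofs of (I), (\ref{gap}) and (\ref{decay}) used only that $p$ is smooth, positive and even. The bound $8/\pi$ is thus common to all such interactions.

The result bears on the question raised in \cite{N02} about the lines $T=\sigma$ and $T=2\sigma$. In the spin wave theory, the $t$th moment of the Boltzmann weight of a vortex scales as $L^{-\pi(t/T-\sigma t^2/T^2)}$. It is smallest at $t=T/2\sigma$, and freezing sets in when this value falls below one. On the Nishimori line it equals $1/2$, which we interpret as the origin of the half vortices of Section 5. The gauge theory thus leads to the same constant as the theory of vortex freezing \cite{NSKL,Tang,Scheidl,CLD}. It contradicts the earlier prediction \cite{RSN}, which leaves no stiff phase on this line.

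Two questions remain open. We have not shown that the jump at $K_c$ is exactly $8/\pi$, and we have not obtained a lower bound on $G(x,y)$ matching (\ref{power}). Together these would give the exponent $\eta=1/8$ at the multicritical point.

\end{document}
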